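\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\ve{\varepsilon}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\fS{\mathfrak{S}}
\newcommand\x{\mathbf{x}}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sums of two squares of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(n)$ be the number of ways of writing $n$ as a sum of two squares of primes. We prove an asymptotic formula for the $k$th moment of $r(n)$ for every $k\geq 4$, and for the number of $n\leq x$ with more than one representation. The latter comes from the Hardy--Littlewood formula for prime zeros of a split quadratic form in four variables, which we also establish. All three results rest on a Gowers norm estimate for thin families of linear systems, whose coefficients may be almost as large as the variables.
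\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the variables in a symmetric Diophantine system are required to be prime, the balance between the diagonal solutions and the remaining ones can change completely. A classical example is provided by sums of two squares. Let
\[
r(n)=\#\{(p,q): \text{$p,q$ prime},\ p^2+q^2=n\},
\qquad
M_k(x)=\sum_{n\leq x}r(n)^k.
\]
Thus $M_k(x)$ counts the prime solutions of $p_1^2+q_1^2=\dots=p_k^2+q_k^2\leq x$. The number of integer solutions has order $x(\log x)^{2^{k-1}-1}$, and so one expects about $x(\log x)^{2^{k-1}-2k-1}$ prime solutions in which the $k$ representations are different. For $k=2$ and $k=3$ these are outnumbered by the diagonal solutions, and
\[
M_k(x)\sim \frac{2^{k-1}\pi x}{(\log x)^2}\qquad (k\leq 3).
\]
This is due to Erd\H{o}s~\cite{erdos} for $k=2$, and to Blomer and Br\"udern~\cite{BB} for $k=3$.

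From $k=4$ onwards the non-diagonal solutions should dominate, and an upper bound sieve can no longer decide the matter. Sabuncu~\cite{sabuncu} has given upper bounds for all of the moments, which are of the expected order when $k\geq 5$. His lower bounds are conditional on an unproved uniform version of the Green--Tao theorem on linear equations in primes. Our first result evaluates all of the remaining moments unconditionally. We write $\chi$ for the non-principal character modulo $4$.

\begin{theorem}\label{t:moments}
Let $k\geq 4$ be an integer and put $m=2^{k-1}$. Then
\[
M_k(x)\sim c_k\, x(\log x)^{m-2k-1}
\]
as $x\to\infty$, where
\[
c_k=\frac{2^{4k-m-1}}{(m-1)!}\prod_{p>2}\left(1-\frac1p\right)^{m-2k}
\left(\frac12+\frac12\left(1-\frac{4}{p-\chi(p)}\right)^k+\frac{m(1+\chi(p))}{p-1}\right)>0.
\]
\end{theorem}

The factors in this product are $1+m\chi(p)/p+O_k(p^{-2})$, and they are to be taken in increasing order of $p$.

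When $k=2$ the non-diagonal solutions are hidden beneath the main term. The work of Erd\H{o}s~\cite{erdos} and Rieger~\cite{rieger} shows that there are $O(x/(\log x)^3)$ of them, and we refer to Sedunova~\cite{sedunova} for related equations in which only some of the variables are prime. We shall count these solutions asymptotically, with the following consequence.

\begin{theorem}\label{t:two}
The number of integers $n\leq x$ that are a sum of two squares of primes in more than one way, disregarding order, is
\[
(1+o(1))\,\frac{\pi^2}{4}\prod_{p>2}\left(1+\frac{6+2\chi(p)}{(p-1)^2}\right)\frac{x}{(\log x)^3}.
\]
All but $o(x/(\log x)^3)$ of these integers have exactly two representations.
\end{theorem}

The shape of the equation $p_1^2+p_2^2=p_3^2+p_4^2$ plays only a small part in this. Let $Q\in\ZZ[x_1,\dots,x_4]$ be a non-singular quadratic form. We call $Q$ \emph{split} if the projective surface $Q=0$ contains a line defined over $\QQ$. For each place $v$ of $\QQ$, let $\omega_v=|d\x/dQ|_v$ be the Leray measure on the non-zero solutions of $Q(\x)=0$ in $\QQ_v^4$. Given a continuous function $W:\RR^4\to\RR$ of compact support, the local densities for the problem of prime zeros are
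\[
\sigma_\infty(W)=\int W\,d\omega_\infty,
\qquad
\sigma_p=\left(1-\frac1p\right)^{-4}\omega_p\bigl((\ZZ_p^*)^4\bigr).
\]

\begin{theorem}\label{t:quadric}
Let $Q$ be split, and assume that its restriction to each coordinate hyperplane is non-singular. Let $\mathcal P$ be the set of zeros $\x\in\ZZ^4$ of $Q$ for which $|x_1|,\dots,|x_4|$ are distinct primes. Then, as $N\to\infty$,
\[
\sum_{\x\in\mathcal P}W(\x/N)=\bigl(\sigma_\infty(W)\,\fS+o(1)\bigr)\frac{N^2}{(\log N)^3},
\qquad
\fS=\prod_p\left(1-\frac1p\right)\sigma_p.
\]
\end{theorem}

This is the analogue for primes of Heath-Brown's formula~\cite{HB} for the integer zeros of such a form, whose number has order $N^2\log N$. Some hypothesis on the coordinate hyperplanes is needed: if $x_i=0$ is tangent to the surface, then $x_i$ factorises under the parametrisation of the zeros.

For general quadratic equations in primes the circle method requires many more variables. Zhao~\cite{zhao} has treated nine variables, Green~\cite{green} and Kowalska~\cite{kowalska} have treated eight, and the preprint~\cite{seven} reaches generic forms in seven. In four variables, Guria, Sharma and Singh~\cite{GSS} count solutions with one prime coordinate, while the preprint~\cite{four} is concerned with the definite equation $p_1^2+\dots+p_4^2=n$. Our argument depends on the rational lines, and it says nothing about forms that are not split.

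\medskip

On a single line, Theorem~\ref{t:quadric} asks for prime values of four binary linear forms. These can be counted by the theorem of Green, Tao and Ziegler~\cite{GT,GTZ}, which Bienvenu~\cite{bienvenu} has extended to coefficients bounded by a power of $\log N$. However, almost all of the zeros lie only on lines whose height is a power of $N$. We shall deal with such lines on average.

Let $\cF$ be a finite non-empty family of systems $L=(L_1,\dots,L_t)$, with repetitions allowed, where
\[
L_i(\beta)=a_i\beta_1+b_i\beta_2+c_i
\]
has integer coefficients. Put $D_{ij}(L)=a_ib_j-a_jb_i$. For $A,E\geq 1$, we say that $\cF$ is \emph{$(A,E)$-spread} if the following hold whenever $i\neq j$:
\begin{enumerate}
\item $D_{ij}(L)\neq 0$ for every $L\in\cF$;
\item $\gcd(a_i,b_i)A/E\leq \max\{|a_i|,|b_i|\}\leq A$ for every $L\in\cF$;
\item the equation $D_{ij}(L)+D_{ij}(L')=D_{ij}(L'')+D_{ij}(L''')$ has at most $E(\#\cF)^4/A^2$ solutions in $\cF^4$.
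\end{enumerate}
For a finitely supported function $f:\ZZ\to\RR$, write $\partial_hf(y)=f(y)f(y+h)$ and define the Gowers norm by
\[
\|f\|_{U^s}^{2^s}=\sum_{y,h_1,\dots,h_s\in\ZZ}\partial_{h_1}\cdots\partial_{h_s}f(y).
\]

\begin{theorem}\label{t:gowers}
Let $t\geq 2$ and $\ve>0$. There exist $s$ and $C$, depending only on $t$ and $\ve$, with the following property. Let $N=AX$ be sufficiently large, where $1\leq A\leq N^{1/2-\ve}$, and let $\cF$ be $(A,E)$-spread. For each $L\in\cF$ let $\cK_L\subseteq[-X,X]^2$ be convex. Let $f_1,\dots,f_t:\ZZ\to[-1,1]$ be supported in $[-3N,3N]$. If
\[
\frac1{\#\cF}\sum_{L\in\cF}\Bigg|\sum_{\beta\in\ZZ^2\cap\cK_L}\prod_{i=1}^tf_i(L_i(\beta))\Bigg|\geq\delta X^2
\]
for some $\delta\in[N^{-\ve/2},1]$, then $\|f_1\|_{U^s}^{2^s}\gg_{t,\ve}(\delta/E)^CN^{s+1}$.
\end{theorem}

There are about $A^{2t}$ possible linear parts, whereas the families in our applications have only about $A^2$ members. The proof uses the concatenation of box norms, which was introduced by Tao and Ziegler~\cite{TZ} and made quantitative by Peluse and Prendiville~\cite{PP}. We follow the version due to Kravitz, Kuca and Leng~\cite{KKL}. Since the losses in Theorem~\ref{t:gowers} are polynomial, it can be combined with the strong Gowers uniformity of the primes obtained by Leng~\cite{leng} and Leng, Sah and Sawhney~\cite{LSS}. The idea of counting primes with these two tools comes from the work of Green and Sawhney~\cite{GS} on primes of the form $p^2+nq^2$.

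Theorem~\ref{t:moments} needs a further step, because for $k\geq 4$ a large proportion of the solutions lie only on lines that are too high for Theorem~\ref{t:gowers}. We group together the representations of $n$ that differ by conjugating small Gaussian primes, and we estimate high moments of the sum over a single group. These moments only involve lines of small height. They show that $r(n)$ is close to a sieve model, for all $n$ outside a very small exceptional set.

The error terms in our results are ineffective, since the uniformity of the primes depends on Siegel's theorem.

\section{Counting on families of lines}

In this section we prove Theorem~\ref{t:gowers}. Its hypotheses are in force throughout, and implied constants may depend on $t$ and $\ve$. We regard $L$ as a uniformly distributed random element of $\cF$.

\subsection{Box norms}

By a \emph{measure} we mean a symmetric probability measure on $\ZZ$ with finite support. For $d\geq 1$ and measures $\mu_1,\dots,\mu_d$, put
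\begin{equation}\label{eq:box}
[f;\mu_1,\dots,\mu_d]
=\sum_{y\in\ZZ}\EE\prod_{\omega\in\{0,1\}^d}f\bigl(y+h_1^{(\omega_1)}+\dots+h_d^{(\omega_d)}\bigr)
=\sum_{y\in\ZZ}\EE\,\partial_{u_1}\cdots\partial_{u_d}f(y).
\end{equation}
Here $h_j^{(0)}$ and $h_j^{(1)}$ have law $\mu_j$, while $u_j$ has law $\mu_j^{*2}=\mu_j*\mu_j$, and all the variables are independent. Each term in the first sum over $y$ is non-negative. For $1\leq e\leq d$, the second expression gives
\begin{equation}\label{eq:recursion}
[f;\mu_1,\dots,\mu_d]=\EE\,[\partial_{u_{e+1}}\cdots\partial_{u_d}f;\mu_1,\dots,\mu_e].
\end{equation}
The following familiar inequality is obtained by applying Cauchy--Schwarz once in each variable.

\begin{lemma}\label{lem:CS}
Let $h=(h_1,\dots,h_d)$ have independent components, each taking finitely many values, and let $h^{(0)},h^{(1)}$ be independent copies of $h$. Let $F$ be a real function of $h$, and let $g_1,\dots,g_d$ be functions bounded by $1$ such that $g_j$ does not depend on $h_j$. Then
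\[
\Big|\EE\, F(h)\prod_{j=1}^dg_j(h)\Big|^{2^d}\leq \EE\prod_{\omega\in\{0,1\}^d}F\bigl(h_1^{(\omega_1)},\dots,h_d^{(\omega_d)}\bigr).
\]
\end{lemma}

Put $H=\lfloor c\delta X/A\rfloor$, where $c>0$ is small in terms of $t$. Since $X/A\geq N^{2\ve}$, we have $H\geq N^\ve$. For $2\leq j\leq t$ and given $L$, let $\mu_j$ be the law of $D_{1j}(L)h$, where $h$ is uniformly distributed on $\ZZ\cap[-H,H]$. These are random measures, supported in $[-N,N]$.

\begin{lemma}\label{lem:local}
We have $\EE\,[f_1;\mu_2,\dots,\mu_t]\gg \delta^{2^{t-1}}N/E$.
\end{lemma}

\begin{proof}
Let $v_j=(b_j,-a_j)$. Adding $v_j$ to $\beta$ leaves $L_j(\beta)$ unchanged and adds $D_{1j}(L)$ to $L_1(\beta)$. Suppose that $|h_2|,\dots,|h_t|\leq H$. Since $\cK_L$ is convex, replacing $\beta$ by $\beta+h_2v_2+\dots+h_tv_t$ in the summand alters the sum over $\beta$ by $O(AHX)$. This is at most $\delta X^2/2$ if $c$ is small enough. After the substitution, the factor involving $f_j$ does not depend on $h_j$, for $j\geq 2$.

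We now average over the $h_j$, and apply Lemma~\ref{lem:CS} and H\"older's inequality. This gives
\[
\delta^{2^{t-1}}X^2\ll \EE\sum_{\beta\in\ZZ^2\cap[-X,X]^2}T_L(L_1(\beta)),
\]
where $T_L(y)\geq 0$ is the term corresponding to $y$ in the first expression~\eqref{eq:box} for $[f_1;\mu_2,\dots,\mu_t]$. By condition~(2), each integer $y$ occurs as $L_1(\beta)$ for $O(EX/A)$ values of $\beta$. The lemma follows.
\end{proof}

\subsection{Concatenation}

The measures $\mu_j$ live on sparse progressions, so that Lemma~\ref{lem:local} does not yet say anything about a Gowers norm. The next two lemmas allow us to replace each $\mu_j$ by a convolution of many independent copies. They are essentially contained in~\cite{KKL}, but we include the proofs.

In both of them, $M\geq 1$ and $f:\ZZ\to[-1,1]$ is supported in $[-M,M]$. Moreover, $(\mu_1,\dots,\mu_d)$ is any random tuple of measures supported in $[-M,M]$, and we write
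\[
\EE\,[f;\mu_1,\dots,\mu_d]=\eta M.
\]

\begin{lemma}\label{lem:step}
Let $(\mu_1',\dots,\mu_d')$ be an independent copy of $(\mu_1,\dots,\mu_d)$. Then
\[
\EE\,\bigl[f;(\mu_1*\mu_1')^{*2},\mu_2^{*2},\dots,\mu_d^{*2},(\mu_2')^{*2},\dots,(\mu_d')^{*2}\bigr]\gg_d\eta^{4^d}M.
\]
\end{lemma}

\begin{proof}
We use the second expression in~\eqref{eq:box}, and remove the factor $f(y)$ by Cauchy--Schwarz. Thus
\[
\eta^2M\ll\EE\sum_y\prod_{\omega\neq 0}f(y+\omega\cdot u)\prod_{\omega'\neq0}f(y+\omega'\cdot u'),
\]
where $u_j$ has law $\mu_j^{*2}$ and $u_j'$ has law $(\mu_j')^{*2}$. Replace $y$ by $y-u_1'-\sum_{j\geq2}(u_j+u_j')$. The factor with $\omega=(1,0,\dots,0)$ becomes
\[
f\Big(y+(u_1-u_1')-\sum_{j\geq2}u_j-\sum_{j\geq 2}u_j'\Big).
\]
The factor with $\omega'=(1,0,\dots,0)$ now involves neither $u_1$ nor $u_1'$. Every other factor has $\omega_j=1$ or $\omega_j'=1$ for some $j\geq2$, and it does not involve $u_j$ or $u_j'$, respectively.

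For fixed $y$ and fixed measures, we may therefore apply Lemma~\ref{lem:CS} to the $2d-1$ variables $(u_1,u_1'),u_2,\dots,u_d,u_2',\dots,u_d'$. Only $O_d(M)$ values of $y$ contribute, and an application of H\"older's inequality finishes the proof.
\end{proof}

Let $(\mu_1^{(c)},\dots,\mu_d^{(c)})$, for $c=1,2,\dots$, be independent copies of the random tuple. By a \emph{word} we mean a convolution $\mu_j^{(c_1)}*\dots*\mu_j^{(c_n)}$, with a single subscript $j$. Its \emph{rank} is the number of distinct superscripts that occur.

\begin{lemma}\label{lem:concat}
Let $\ell\geq1$. There is a list of words $\nu_1,\dots,\nu_e$ of rank at least $\ell$, whose subscripts and superscripts depend only on $d$ and $\ell$, such that
\[
\EE\,[f;\nu_1,\dots,\nu_e]\gg_{d,\ell}\eta^{O_{d,\ell}(1)}M.
\]
\end{lemma}

\begin{proof}
Suppose first that $\ell=2$. We begin with the list $\mu_1^{(1)},\dots,\mu_d^{(1)}$ and modify it repeatedly. At any stage, and for each superscript $c$ in use, let $n_c$ be the number of words in the list whose only superscript is $c$.

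Suppose that $n_c\geq 1$. We condition on all the copies other than the $c$th, and use~\eqref{eq:recursion} to absorb into $f$ the words that do not involve $c$. We then apply Lemma~\ref{lem:step} to the words that do involve $c$, placing one of rank $1$ first and enlarging $M$ by a constant factor if necessary. The independent copy is formed by changing $c$ to a new superscript $c'$. By Jensen's inequality and~\eqref{eq:recursion}, we obtain a lower bound of the required shape for a new list of words.

In the new list, $c$ and $c'$ each have $n_c-1$ words of rank $1$, and the other counts are as before. Hence the positive integer $\sum_c3^{n_c}$ has decreased. The process therefore stops after $O_d(1)$ steps, and then every word has rank at least $2$.

For larger $\ell$, we apply the case $\ell=2$ to the random tuple $(\nu_1,\dots,\nu_e)$ itself, forming its independent copies with disjoint sets of superscripts. This doubles the lower bound for the rank, and we repeat as often as necessary.
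\end{proof}

\subsection{Equidistribution}

We return to the measures $\mu_2,\dots,\mu_t$ of Lemma~\ref{lem:local}, and show that a word of large rank is well spread over an interval of length about $N$.

\begin{lemma}\label{lem:flat}
Let $n=\lceil 2/\ve\rceil+3$. If $\nu$ is a word of rank at least $4n+1$, then
\[
\EE\sum_{y\in\ZZ}\nu(y)^2\ll\frac{E^n}{\delta N}.
\]
\end{lemma}

\begin{proof}
Let $j$ be the subscript of $\nu$ and write $D=D_{1j}(L)$. Put
\[
\psi(\xi)=\frac1{2H+1}\sum_{|h|\leq H}e^{2\pi ih\xi},
\qquad
\phi(\xi)=\EE\,\psi(D\xi)^2.
\]
By Parseval's identity and independence, the quantity to be estimated is at most $\int_0^1\phi^{4n+1}$. Since $D\neq0$, we have $\int_0^1\phi=1/(2H+1)$.

The function $\psi^2$ is the Fourier transform of a probability measure. Hence Cauchy--Schwarz gives $\phi(\xi)^2\leq\EE\,\psi((D-D')\xi)^2$, where $D'$ is an independent copy of $D$. Put $V=4A^2$, so that $|D-D'|\leq V$. A second application of Cauchy--Schwarz, together with condition~(3), yields
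\[
\phi(\xi)^4\ll\frac EV\sum_{|v|\leq V}\min\bigl\{1,(H\|v\xi\|)^{-2}\bigr\}.
\]
Suppose that $|\xi-a/q|\leq q^{-2}$ with $\gcd(a,q)=1$. As $v$ runs over $\lceil q/2\rceil$ consecutive integers, the points $v\xi$ are at least $1/(2q)$ apart modulo $1$. It follows that
\[
\phi(\xi)^4\ll\frac EV\left(\frac Vq+1\right)\left(\frac qH+1\right)
=E\left(\frac1q+\frac1H+\frac1V+\frac q{VH}\right).
\]

Let $R_0=\min\{V,H\}$. For $R\geq1$, let $\mathfrak M(R)$ be the set of $\xi\in[0,1]$ such that $\|q\xi\|\leq R/(VH)$ for some positive integer $q\leq R$. This set has measure $O(R^2/(VH))$. If $R\leq R_0$, then Dirichlet's approximation theorem and the last estimate show that $\phi^4\ll E/R$ outside $\mathfrak M(R)$. On summing over dyadic values of $R$, we deduce that
\[
\int_0^1\phi^{4n+1}\ll\frac{E^n}{VH}\sum_{i\geq0}2^{(2-n)i}+\Big(\frac E{R_0}\Big)^n\int_0^1\phi\ll\frac{E^n}{VH},
\]
since $R_0^n\geq V$. Finally, $VH\gg\delta N$.
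\end{proof}

\subsection{Proof of Theorem~\ref{t:gowers}}

Lemmas~\ref{lem:local} and~\ref{lem:concat} provide words $\nu_1,\dots,\nu_e$ of rank at least $4n+1$, with $e=O(1)$, such that
\[
\EE\,[f_1;\nu_1,\dots,\nu_e]\gg(\delta/E)^{O(1)}N.
\]
The bracket is always $O(N)$. By Lemma~\ref{lem:flat} and Markov's inequality, we can therefore fix the random measures in such a way that
\[
[f_1;\nu_1,\dots,\nu_e]\gg(\delta/E)^{O(1)}N
\quad\text{and}\quad
\|\nu_i\|_2^2\ll(E/\delta)^{O(1)}N^{-1}\quad(1\leq i\leq e).
\]
We have $\|\nu_i^{*2}\|_2\leq\|\nu_i\|_2$. Applying Cauchy--Schwarz to the second expression in~\eqref{eq:box}, we obtain
\[
[f_1;\nu_1,\dots,\nu_e]^2\leq\prod_{i=1}^e\|\nu_i\|_2^2\sum_{u\in\ZZ^e}\Big(\sum_y\partial_{u_1}\cdots\partial_{u_e}f_1(y)\Big)^2
=\|f_1\|_{U^{e+1}}^{2^{e+1}}\prod_{i=1}^e\|\nu_i\|_2^2.
\]
This proves Theorem~\ref{t:gowers}, with $s=e+1$.

\section{Counting prime points on a split quadric}

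From now on $N$ is large, and we set
\[
\cL=\log N,\qquad w=\exp\bigl((\log\cL)^2\bigr).
\]
For $n\in\ZZ$, let $\theta(n)=\log|n|$ if $|n|$ is prime, and let $\theta(n)=0$ otherwise. For $v\geq2$, let
\[
\Lambda_v(n)=\prod_{p\leq v}\frac p{p-1}\,\mathbf 1_{p\nmid n}.
\]
Both functions are taken to vanish at non-integers. Note that $w$ exceeds any fixed power of $\cL$, and that $\Lambda_w\ll(\log\cL)^2$. The letter $J$ will denote an arbitrarily large constant, on which implied constants may depend.

\subsection{Sieves and Gowers norms}

We need the fundamental lemma of sieve theory in the following form.

\begin{lemma}\label{lem:FL}
Fix $n,t\geq1$. Let $\cK\subseteq\prod_{i\leq n}[-Y_i,Y_i]$ be convex, where $Y_i\geq\exp(\cL^{1/2})$, and let $z\leq\exp(2\cL^{1/10})$. For each prime $p\leq z$, let $\Omega_p\subseteq(\ZZ/p\ZZ)^n$ have density $\delta_p$, where either $\delta_p\leq t/p$ or $\delta_p=1$. Then the number of points of $\ZZ^n\cap\cK$ whose reduction avoids every $\Omega_p$ is
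\[
\vol(\cK)\prod_{p\leq z}(1-\delta_p)+O\bigl(Y_1\cdots Y_n\cL^{-J}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that no $\delta_p$ equals $1$. Put $Y=\min_iY_i$. For square-free $d\leq Y$, the number of points lying in $\Omega_p$ for all $p\mid d$ is
\[
\vol(\cK)\prod_{p\mid d}\delta_p+O(Y_1\cdots Y_nd/Y).
\]
The result now follows from~\cite[Lemma~6.3]{IK}, with sieve weights of level $Y^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:upper}
Fix $t\geq2$ and $g\geq1$. Let $L_1,\dots,L_t$ be integral binary linear forms, and suppose that $D=\prod_{i<j}D_{ij}(L)$ is non-zero. For $X\geq2$, the number of $\beta\in\ZZ^2\cap[-X,X]^2$ for which every $|L_i(\beta)|/g$ is prime is
\[
\ll\frac{X^2}{(\log X)^t}\prod_{p\mid D}\left(1+\frac1p\right)^t,
\]
uniformly in the coefficients.
\end{lemma}

\begin{proof}
There are $O(X^{11/10})$ points at which one of the primes is at most $X^{1/10}$. For the others we apply the same sieve, using the primes $p\leq X^{1/10}$ that do not divide $gD$. At each such prime we remove $t$ distinct lines through the origin, whose union has density $t/p+O(p^{-2})$.
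\end{proof}

The product over $p\mid D$ is $\cL^{o(1)}$ whenever $|D|\leq N^{O(1)}$. To average it we note that, for fixed $C>0$ and any finite set $\mathcal S$ of primes,
\begin{equation}\label{eq:telescope}
\prod_{p\in\mathcal S}\Big(1+\frac Cp\Big)-1
\leq\sum_{p\in\mathcal S}\frac Cp\prod_{p'<p}\Big(1+\frac C{p'}\Big)
\ll\sum_{p\in\mathcal S}\frac{(\log p)^C}p.
\end{equation}
Let $D\in\ZZ[\alpha_1,\alpha_2]$ be a fixed non-zero polynomial and let $A\geq 2$. On $[-A,A]^2$, a prime $p\leq A$ divides $O(A^2/p)$ of its values, and a non-zero value has $O(1)$ larger prime factors. Hence~\eqref{eq:telescope} gives
\begin{equation}\label{eq:average}
\sum_{\substack{\alpha\in\ZZ^2\cap[-A,A]^2\\D(\alpha)\neq0}}\ \prod_{p\mid D(\alpha)}\left(1+\frac1p\right)^t\ll A^2.
\end{equation}

The deep input in our work is a theorem of Leng~\cite{leng}, which relies on the quasi-polynomial inverse theorem of Leng, Sah and Sawhney~\cite{LSS}. It is also the input used in~\cite{GS}. If $\Lambda$ is the von Mangoldt function and $z=\exp((\log M)^{1/10})$, it states that
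\begin{equation}\label{eq:leng}
\bigl\|(\Lambda-\Lambda_z)\mathbf 1_{[1,M]}\bigr\|_{U^s}^{2^s}\ll_{s,J}M^{s+1}(\log M)^{-J}
\end{equation}
for all $s$ and $J$. It will be convenient to lower the sifting level from $z$ to $w$.

\begin{lemma}\label{lem:uniform}
If $M\asymp N$, then $\|(\theta-\Lambda_w)\mathbf 1_{[-M,M]}\|_{U^s}^{2^s}\ll_s N^{s+1}\cL^{-J}$.
\end{lemma}

\begin{proof}
Higher prime powers make a negligible contribution. By~\eqref{eq:leng}, symmetry and the triangle inequality, it suffices to treat $(\Lambda_z-\Lambda_w)\mathbf 1_{[1,M]}$. We expand the norm and discard the $O(M^{s-1})$ tuples $h$ for which two of the sums $\omega\cdot h$ coincide, where $\omega\in\{0,1\}^s$.

For each remaining $h$ we obtain an alternating sum of expressions
\[
\sum_{y\in I_h}\prod_\omega\Lambda_{v_\omega}(y+\omega\cdot h),
\]
where $v_\omega\in\{w,z\}$ and $I_h$ is an interval. By Lemma~\ref{lem:FL}, each of these is the length of $I_h$ times a product of local factors, up to an error $O(N\cL^{-J})$. The factors with $p\leq w$ do not depend on the choice of the $v_\omega$, and their product is $O(\cL)$. A factor with $p>w$ is $1+O(p^{-2})$, unless $p$ is one of the $O(\cL)$ primes dividing some $(\omega-\omega')\cdot h$ with $\omega\neq\omega'$, in which case it is $1+O(1/p)$. The product of these factors is therefore $1+O(\cL/w)$, and the main terms cancel to the required accuracy.
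\end{proof}

Dilating the argument of a function by a positive integer does not alter its Gowers norms. After truncating and rescaling the functions, Theorem~\ref{t:gowers} and Lemma~\ref{lem:uniform} therefore give the following result.

\begin{corollary}\label{cor:primes}
Fix $t\geq 2$, an integer $g\geq1$, and $\ve,C>0$. Suppose that $AX\asymp N$ and $1\leq A\ll N^{1/2-\ve}$. Let $\cF$ be an $(A,\cL^C)$-spread family with constant terms $|c_i|\leq AX$, and let $\cK_L\subseteq[-X,X]^2$ be convex. Let $f_1,\dots,f_t$ be real functions that are $O(\cL^C)$ on $[-3AX,3AX]$, one of which is $n\mapsto\theta(n/g)-\Lambda_w(n/g)$. Then
\[
\frac1{\#\cF}\sum_{L\in\cF}\Bigg|\sum_{\beta\in\ZZ^2\cap\cK_L}\prod_{i=1}^tf_i(L_i(\beta))\Bigg|\ll X^2\cL^{-J}.
\]
\end{corollary}

\subsection{The two rulings}

Let $Q$ and $W$ be as in Theorem~\ref{t:quadric}. In the rest of this section implied constants may depend on them, and $|\cdot|$ is the maximum norm on $\RR^2$.

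Since $Q$ is split, it is equivalent over $\QQ$ to the determinant on $2\times2$ matrices. Thus there is an invertible linear map $\Phi:M_2(\QQ)\to\QQ^4$ with integer coefficients, and a rational number $\kappa\neq 0$, such that $Q(\Phi(Y))=\kappa\det Y$. Put $\Delta=|\det\Phi|$ and
\[
B(\alpha,\beta)=\bigl(B_1(\alpha,\beta),\dots,B_4(\alpha,\beta)\bigr)=\Phi(\alpha\beta^T).
\]
If $\alpha,\beta\in\ZZ^2$ are primitive, then the greatest common divisor $g$ of the $B_i(\alpha,\beta)$ divides $\Delta$. Every primitive zero of $Q$ equals $B(\alpha,\beta)/g$ for exactly two primitive pairs $(\alpha,\beta)$, and its size has order $|\alpha||\beta|$.

Our hypothesis on the coordinate hyperplanes says that each bilinear form $B_i$ is non-degenerate. Fix $\alpha$ and regard the $B_i$ as linear forms in $\beta$. Their coefficient vectors have size of order $|\alpha|$, and they have bounded content when $\alpha$ is primitive. Their determinants $D_{ij}(\alpha)$ are quadratic forms in $\alpha$. None of these vanishes identically, for otherwise the non-degenerate forms $B_i$ and $B_j$ would be proportional.

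We claim that the equation
\begin{equation}\label{eq:energy}
D_{ij}(\alpha)+D_{ij}(\alpha')=D_{ij}(\alpha'')+D_{ij}(\alpha''')
\end{equation}
has $O(A^6\log A)$ solutions in vectors of size $O(A)$, for $A\geq2$. To see this, diagonalise $D_{ij}$ as $a\xi^2+b\eta^2$, where $\xi,\eta$ are independent integral linear forms and $a\neq0$. Once the four values of $\eta$ are chosen, the value of $\xi_1^2+\xi_2^2-\xi_3^2-\xi_4^2$ is prescribed. By Cauchy--Schwarz the number of choices is greatest when this value is $0$, and it is then $O(A^2\log A)$. All of these remarks remain true with $\alpha$ and $\beta$ interchanged.

The fibres of $B$ are the orbits of the action $(\alpha,\beta)\mapsto(\lambda\alpha,\beta/\lambda)$. At each place $v$ we have
\begin{equation}\label{eq:jacobian}
d\alpha\,d\beta=|\kappa/\Delta|_v\,d\omega_v\,\frac{d\lambda}{|\lambda|_v}.
\end{equation}
Indeed, the Leray measure for the determinant is $dY_{11}dY_{12}dY_{21}/|Y_{11}|_v$, which equals $|\alpha_1|_v\,d\alpha_2\,d\beta$ when $\alpha_1$ is held fixed. Passing from the determinant to $Q$ multiplies it by $|\Delta/\kappa|_v$.

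\subsection{A dyadic range}

Let $S(A)$ be the sum of $W(\x/N)\theta(x_1)\cdots\theta(x_4)$ over the primitive pairs $(\alpha,\beta)$ with $A<|\alpha|\leq2A$ whose associated zero $\x$ belongs to $\mathcal P$.

\begin{lemma}\label{lem:dyadic}
Let $\ve>0$. Uniformly for $N^\ve\leq A\leq N^{1/2-\ve}$, we have
\[
S(A)=\bigl(2(\log2)\,\sigma_\infty(W)\,\fS+o(1)\bigr)N^2.
\]
\end{lemma}

\begin{proof}
Put $X=N/A$. The forms $D_{ij}$ have $O(1)$ primitive zeros, and so they do not vanish at any primitive $\alpha$ in our range. Hence there are $O(A^2X)$ relevant pairs with $|B_i|=|B_j|$ for some $i\neq j$, and these may be included or excluded at will. If $g\mid\Delta$ and the numbers $|B_i|/g$ are distinct primes, then $g$ is the greatest common divisor of the $B_i$, and any common factor of $\beta_1$ and $\beta_2$ divides $\Delta$. It follows that
\[
S(A)=\sum_{g\mid\Delta}\ \sideset{}{'}\sum_{\substack{\alpha,\beta\\ A<|\alpha|\leq2A}}W\left(\frac{B(\alpha/A,\beta/X)}g\right)\prod_{i=1}^4\theta\left(\frac{B_i(\alpha,\beta)}g\right)+o(N^2),
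\]
where the dash means that $\alpha$ is primitive and $\gcd(\beta_1,\beta_2,\Delta)=1$.

Fix $g$, and a box $\mathcal B\subset\RR^4$ of positive volume on which $1\leq|\alpha|\leq2$. Consider the dashed sum of $\prod_i\theta(B_i/g)$ over the pairs with $(\alpha/A,\beta/X)\in\mathcal B$. We split $\beta$ into residue classes modulo $\Delta$. In each class we obtain a family of systems, indexed by $\gg A^2$ primitive vectors $\alpha$. By the bound for~\eqref{eq:energy}, this family is $(A',\cL^2)$-spread for some $A'\asymp A$. Corollary~\ref{cor:primes} therefore allows us to replace each $\theta$ in turn by $\Lambda_w$, with error $o(N^2)$.

Only $O(A^2/w)$ vectors $\alpha$ are divisible by a prime exceeding $w$, so that primitivity need only be imposed at primes $p\leq w$. We split $(\alpha,\beta)$ into classes modulo $\Delta^2$ and apply Lemma~\ref{lem:FL} in four dimensions. The sum becomes $(\vol(\mathcal B)\prod_pc_p(g)+o(1))N^2$, where
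\[
c_p(g)=\left(1-\frac1p\right)^{-4}\vol\left\{(\alpha,\beta)\in(\ZZ_p^2\setminus p\ZZ_p^2)^2:\ |B_i(\alpha,\beta)|_p=|g|_p\text{ for all $i$}\right\}.
\]
For large $p$, each $B_i$ vanishes modulo $p$ with density $1/p+O(p^{-2})$, and any two of them vanish together with density $O(p^{-2})$. Thus $c_p(g)=1+O(p^{-2})$ and the product converges.

The weights $\theta$ are non-negative, and so we may pass from boxes to the function $W(B/g)$ by approximating it from above and below with step functions. By~\eqref{eq:jacobian}, its integral over $1<|\alpha|\leq2$ is $2(\log2)|\kappa/\Delta|\,g^2\sigma_\infty(W)$. Hence
\[
\frac{S(A)}{N^2}=2(\log2)\,|\kappa/\Delta|\,\sigma_\infty(W)\prod_p\sum_{e\geq0}p^{2e}c_p(p^e)+o(1),
\]
since $c_p(p^e)=0$ unless $p^e\mid\Delta$.

For each zero $\x\in(\ZZ_p^*)^4$ of $Q$, there is exactly one $e$ for which $p^e\x$ is the image of a primitive pair. The primitive pairs above $p^e\x$ form a single orbit of $\ZZ_p^*$, and multiplication by $p^e$ scales $\omega_p$ by $p^{-2e}$. It follows from~\eqref{eq:jacobian} that
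\[
\sum_{e\geq0}p^{2e}c_p(p^e)=|\kappa/\Delta|_p\left(1-\frac1p\right)\sigma_p.
\]
The factors involving $\kappa/\Delta$ cancel, by the product formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quadric}]
All of the relevant pairs satisfy $|\alpha||\beta|\ll N$. Suppose that $|\alpha|\leq|\beta|$, and put $X=N/|\alpha|\gg N^{1/2}$. For given $\alpha$, there are $O(X^2\cL^{-5})$ vectors $\beta$ for which some $|x_i|$ is at most $N\cL^{-5}$. By symmetry, there are $O(N^2\cL^{-4})$ zeros with a small coordinate in this sense. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{\x\in\mathcal P}W(\x/N)\theta(x_1)\cdots\theta(x_4)=\bigl(\sigma_\infty(W)\fS+o(1)\bigr)N^2\cL,
\end{equation}
and zeros with a small coordinate may be ignored in doing so.

If $D_{ij}(\alpha)=0$, then $x_i/x_j$ takes one of $O(1)$ values. As $|x_i|$ and $|x_j|$ are distinct primes, they are then bounded, and so these pairs may be ignored too. For any $A\ll N^{1/2}$, Lemma~\ref{lem:upper} and~\eqref{eq:average} show that the remaining pairs with $A<|\alpha|\leq2A$ contribute $O(N^2)$. The same holds with $\alpha$ and $\beta$ interchanged.

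Let $\ve>0$ be small. There are $(1/2-2\ve)\cL/\log2+O(1)$ dyadic ranges for $|\alpha|$ to which Lemma~\ref{lem:dyadic} applies, and equally many for $|\beta|$. A pair that is covered twice has $|\alpha||\beta|\ll N^{1-2\ve}$, and so gives a zero with small coordinates. For a pair that is not covered, $\min\{|\alpha|,|\beta|\}$ lies in one of $O(\ve\cL)$ dyadic ranges. Since each zero comes from two pairs, the left hand side of~\eqref{eq:goal} is
\[
\bigl(\sigma_\infty(W)\fS+O(\ve)+o(1)\bigr)N^2\cL.
\]
We complete the proof by letting $\ve$ tend to $0$.
\end{proof}

\section{Sums of two squares of primes}

We now put $N=x^{1/2}$ and work in $\ZZ[i]$, with $|\cdot|$ the complex modulus. We write $z\approx z'$ if $z/z'$ is a unit. Suppose that $z_1,\dots,z_k$ are non-zero and have the same norm. Up to a unit, each $z_j$ is obtained by conjugating some of the prime factors of $z_1$. On grouping these factors according to the set of $j$ for which they are conjugated, we find Gaussian integers $\gamma_S$, indexed by the subsets $S\subseteq\{2,\dots,k\}$, such that
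\begin{equation}\label{eq:factor}
z_j\approx\prod_{S\not\ni j}\gamma_S\prod_{S\ni j}\overline{\gamma_S}\qquad(1\leq j\leq k).
\end{equation}

For non-zero $c,c'\in\ZZ[i]$, the real and imaginary parts of $c\beta$ and $c'\beta$ are four linear forms in $\beta$. Up to sign, their determinants are
\begin{equation}\label{eq:dets}
|c|^2,\quad|c'|^2,\quad\re(c\overline{c'}),\quad\im(c\overline{c'}).
\end{equation}
If $|c|=|c'|$, then these are all non-zero unless $c\approx c'$.

\subsection{Integers with two representations}

\begin{proof}[Proof of Theorem~\ref{t:two}]
We apply Theorem~\ref{t:quadric} to $Q=x_1^2+x_2^2-x_3^2-x_4^2$. For odd $p$, the number of solutions of $x_1^2+x_2^2\equiv n\bmod p$ in units is
\begin{equation}\label{eq:circle}
(p-1)(1+\chi(p))\quad\text{if $p\mid n$},
\qquad
p-\chi(p)-2-2\Big(\frac np\Big)\quad\text{if $p\nmid n$}.
\end{equation}
On summing the squares of these numbers and using Hensel's lemma, we find that
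\[
\left(1-\frac1p\right)\sigma_p=1+\frac{6+2\chi(p)}{(p-1)^2}.
\]
Let $\Pi$ be the product of these factors over $p>2$. On $(\ZZ_2^*)^4$ the values of $Q$ are uniformly distributed in $8\ZZ_2$, whence $\sigma_2=8$ and $\fS=4\Pi$. The part of the cone with positive coordinates and $x_1^2+x_2^2\leq1$ has measure $(\pi/4)^2$, and its boundary has measure zero. Hence the number of quadruples of distinct primes with $p_1^2+p_2^2=p_3^2+p_4^2\leq x$ is
\begin{equation}\label{eq:quadruples}
(2\pi^2\Pi+o(1))\frac x{(\log x)^3}.
\end{equation}
We may ignore the integers $2p^2$. Any other integer with exactly two representations accounts for eight quadruples. It remains to show that only $o(x\cL^{-3})$ quadruples come from integers that have a third representation.

As in Erd\H{o}s's treatment of the multiplication table, we use the number of prime factors. Let $\Omega(z)$ count the Gaussian prime factors of $z$ with multiplicity. For fixed $0<y<2$ we have
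\begin{equation}\label{eq:rankin}
\sum_{0<|\gamma|\leq N}y^{\Omega(\gamma)}|\gamma|^{-2}\ll\cL^y.
\end{equation}
Given a quadruple, write $z_1=p_1+ip_2\approx\alpha\beta$ and $z_2=p_3+ip_4\approx\overline\alpha\beta$. Since the primes are distinct, neither $\alpha$ nor $\beta$ is associated to its conjugate. By Lemma~\ref{lem:upper} and~\eqref{eq:average}, there are $O(\ve x\cL^{-3})$ quadruples with $\min\{|\alpha|,|\beta|\}\leq N^\ve$.

Among the others, consider those with $\Omega(\alpha)>\frac54\log\cL$. Applying Lemma~\ref{lem:upper} in the variable $\beta$, and then~\eqref{eq:rankin} with $y=5/4$, we see that their number is
\[
\ll_\ve x\cL^{-4+\frac54-\frac54\log\frac54+o(1)}\ll x\cL^{-3.02}.
\]
The same argument applies to $\Omega(\beta)$. Since $\ve$ is arbitrary, all but $o(x\cL^{-3})$ of the quadruples satisfy $\Omega(z_1)\leq\frac52\log\cL$.

Finally we count the triples $z_1,z_2,z_3$ of different representations for which this inequality holds. There are four factors in~\eqref{eq:factor}. After conjugating $z_2$ or $z_3$ if necessary, we may assume that $\gamma_\emptyset$ is the largest of them, so that the product of the other three has modulus at most $N^{3/4}$. We apply Lemma~\ref{lem:upper} to the six linear forms in $\gamma_\emptyset$, and then sum over the other three factors using~\eqref{eq:rankin} with $y=5/6$. The number of triples is
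\[
\ll x\cL^{-6+\frac52+\frac52\log\frac65+o(1)}\ll x\cL^{-3.04},
\]
and the theorem follows.
\end{proof}

\subsection{Comparison with a sieve model}

For $z\in\ZZ[i]$, put
\[
F(z)=\theta(\re z)\theta(\im z),
\qquad
F_v(z)=\Lambda_v(\re z)\Lambda_v(\im z).
\]
These functions are unchanged when $z$ is multiplied by a unit. Let $\Gamma_n$ be a set of representatives for the Gaussian integers of norm $n$ modulo units, and define
\[
\rho(n)=\#\Gamma_n,\qquad R(n)=\sum_{z\in\Gamma_n}F(z),\qquad R_v(n)=\sum_{z\in\Gamma_n}F_v(z).
\]
Thus $R(n)$ is a weighted version of $r(n)$. If $g\geq0$ is multiplicative and is bounded by a fixed power of the divisor function $\tau$, then
\begin{equation}\label{eq:shiu}
\sum_{n\leq x}g(n)\ll\frac x{\log x}\exp\Big(\sum_{p\leq x}\frac{g(p)}p\Big),
\end{equation}
as follows from Shiu's theorem~\cite{shiu}. In particular, $\sum_{n\leq x}\rho(n)^y\ll x\cL^{2^{y-1}-1}$ for fixed $y>0$.

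The next result is the main step in the proof of Theorem~\ref{t:moments}. Apart from the factor $\cL^\ve$, its error term is what one would expect if the $\rho(n)$ representations were prime independently, each with probability about $\cL^{-2}$.

\begin{lemma}\label{lem:concentration}
Let $\ve>0$. For all but $O_\ve(x\cL^{-J})$ integers $n\leq x$, we have
\[
|R(n)-R_w(n)|\leq\cL^\ve\bigl(\cL^2+\cL\rho(n)^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\rho(n)>0$. Let $u=\frac\ve2\log\cL$ and $y=x^{1/u}$. Write $n=de$, where the prime factors of $d$ are at most $y$ and those of $e$ exceed $y$. Then $\rho(d)\leq\rho(n)$ and $\rho(e)\leq2^u\leq\cL^{\ve/2}$.

Put $\sigma=C/\log y$, for a large constant $C$. The number of $n\leq x$ with $d>x^{1/4}$ is at most
\[
x^{1-\sigma/4}\prod_{p\leq y}(1-p^{\sigma-1})^{-1}\ll_Cx\cL^{1-C\ve/8},
\]
and so these integers may be discarded. We may also discard those that have a square divisor exceeding $\cL^{2J}$. Let $\mathcal D$ be the set of $d\leq x^{1/4}$ with no such square divisor.

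Put $G=F-F_w$ and
\[
T(d,\beta)=\sum_{\gamma\in\Gamma_d}G(\gamma\beta),
\qquad
Z_d=\cL^2+\cL\rho(d)^{1/2}.
\]
We have $R(n)-R_w(n)=\sum_{\beta\in\Gamma_e}T(d,\beta)$. If the desired inequality fails for $n$, it follows that $|T(d,\beta)|>\cL^{\ve/2}Z_d$ for some $\beta\in\Gamma_e$. It will therefore be enough to show that
\begin{equation}\label{eq:highmoment}
\sum_{d\in\mathcal D}Z_d^{-K}\sum_{|\beta|^2\leq x/d}T(d,\beta)^K\ll_Kx\cL^2
\end{equation}
for every even $K\geq2$, since we can then take $K\geq2(J+2)/\ve$. Note that positivity has allowed us to drop all conditions on the prime factors of $\beta$.

On expanding $T(d,\beta)^K$ we obtain terms
\[
G(\gamma_1\beta)^{e_1}\cdots G(\gamma_b\beta)^{e_b},
\]
where $\gamma_1,\dots,\gamma_b\in\Gamma_d$ are distinct and the $e_j$ are positive integers with sum $K$. We fix $b$ and the exponents.

Suppose first that every $e_j$ is at least $2$, so that $2b\leq K$. We have $G\ll\cL^2$ and $|G|\leq F+\cL^{o(1)}$. By~\eqref{eq:dets} and Lemma~\ref{lem:upper}, the sum of $\prod_j|G(\gamma_j\beta)|$ over $\beta$ is at most $\cL^{o(1)}x/d$. Hence the sum over $\beta$ and the $\gamma_j$ is
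\[
\ll\rho(d)^b\cL^{2(K-b)+o(1)}\frac xd
=\bigl(\cL\rho(d)^{1/2}\bigr)^{2b}(\cL^2)^{K-2b}\cL^{o(1)}\frac xd
\leq Z_d^K\cL^{o(1)}\frac xd.
\]
These terms contribute at most $x\cL^{1+o(1)}$ to~\eqref{eq:highmoment}.

Suppose next that some exponent, say $e_1$, equals $1$. For the first factor we use the identity
\[
G(z)=(\theta-\Lambda_w)(\re z)\,\theta(\im z)+\Lambda_w(\re z)\,(\theta-\Lambda_w)(\im z),
\]
and we expand the others by the binomial theorem. This leaves $O_K(1)$ products of the kind considered in Corollary~\ref{cor:primes}, with $t=2b$ and $g=1$.

Let $A\ll N^{1/4}$ be a power of $2$, and put $X=2N/A$. Let $\cF$ be the family of systems arising from the tuples $(\gamma_1,\dots,\gamma_b)$ with $d\in\mathcal D$ and $A^2/4<d\leq A^2$. Then $\#\cF\ll A^2\cL^{O(1)}$. If $\#\cF\leq A^2\cL^{-2K}$, the contribution from this range is trivially $O(x)$. Otherwise we claim that $\cF$ is $(A,\cL^{O(1)})$-spread.

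Condition~(1) follows from~\eqref{eq:dets}. Condition~(2) holds because a positive integer dividing some $\gamma_j$ has its square dividing $d$, and so is at most $\cL^J$. For condition~(3), fix one of the determinants and let $a(v)$ be the number of members of $\cF$ for which it equals $v$. By~\eqref{eq:dets}, we must have $0<|v|\leq d$, and $d^2-v^2$ must be a square. In such a pair $(v,d)$ there are at most $\tau(v^2)$ choices of $d$ for given $v$, and $O(\tau(d^2))$ choices of $v$ for given $d$. Each $d$ accounts for at most $\tau(d)^b$ tuples. It follows from Cauchy--Schwarz that
\[
\sum_va(v)^2\leq\sum_{(v,d)}\tau(v^2)\tau(d)^{2b}\leq\sum_{(v,d)}\bigl(\tau(v^2)^2+\tau(d)^{4b}\bigr)\ll A^2\cL^{O(1)}.
\]
The equation in condition~(3) has at most $(\#\cF)^2\sum_va(v)^2$ solutions, which establishes the claim.

Since $Z_d\geq1$, Corollary~\ref{cor:primes} shows that this range also contributes $O(x)$. Summing over the $O(\cL)$ values of $A$ gives~\eqref{eq:highmoment}.
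\end{proof}

\subsection{Moments of the model}

Fix $k\geq4$ and recall that $m=2^{k-1}$. Implied constants may now depend on $k$. We first reduce the sifting level from $w$ to a constant.

\begin{lemma}\label{lem:truncate}
If $v$ is a sufficiently large constant, then
\[
\sum_{n\leq x}R_w(n)^k=\sum_{n\leq x}R_v(n)^k+O\bigl((v^{-1/2}+o(1))x\cL^{m-1}\bigr).
\]
\end{lemma}

\begin{proof}
Let $v'\in\{v,w\}$. We expand the $k$th power and extract the greatest common divisor $\beta$ of $z_1,\dots,z_k$. This gives
\[
\sum_{n\leq x}R_{v'}(n)^k=\frac14\sum_{\mathbf c}\ \sum_{0<|\beta|\leq N/|c_1|}\ \prod_{j=1}^kF_{v'}(c_j\beta),
\]
where $\mathbf c$ runs over the tuples in $\bigcup_{d\leq x}\Gamma_d^k$ with no common factor.

For each $\mathbf c$, choose a factorisation~\eqref{eq:factor}. Since $\gamma_\emptyset$ is a unit, $\mathbf c$ is determined by the other $m-1$ factors $\gamma_S$, and the product of their moduli is $|c_1|$. Hence $\sum_{\mathbf c}|c_1|^{-2}\ll\cL^{m-1}$. The tuples for which $|c_1|>N\exp(-\cL^{1/2})$, or for which one of these $m-1$ factors has modulus at most $w$, contribute $O(\cL^{m-3/2})$ to this sum. We may discard them, since $F_{v'}\leq\cL^{o(1)}$.

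For the remaining tuples, Lemma~\ref{lem:FL} shows that the sum over $\beta$ is
\[
\frac{\pi x}{|c_1|^2}\Big(\prod_{p\leq v'}\lambda_p(\mathbf c)+O(\cL^{-1})\Big),
\]
where $(1-1/p)^{2k}\lambda_p(\mathbf c)$ is the proportion of $\beta$ modulo $p$ at which none of the $2k$ linear forms vanishes. Let $D(\mathbf c)$ be the product of the determinants of these forms. If $p$ divides some $c_j$, then $\lambda_p(\mathbf c)=0$. Otherwise $\lambda_p(\mathbf c)=1+O(1/p)$, and this improves to $1+O(p^{-2})$ when $p\nmid D(\mathbf c)$. By~\eqref{eq:telescope}, the products up to $w$ and up to $v$ therefore differ by
\begin{equation}\label{eq:tail}
\ll(\log v)^{2k}\Bigg(\frac1v+\sum_{\substack{v<p\leq w\\p\mid D(\mathbf c)}}\frac{(\log p)^{O(1)}}p+\sum_{j=1}^k\sum_{\substack{v<p\leq w\\p\mid c_j}}1\Bigg).
\end{equation}

Up to sign, $D(\mathbf c)$ is a fixed polynomial in the real and imaginary parts of the $\gamma_S$. It is not identically zero, by~\eqref{eq:dets}, since any two indices are separated by some set $S$. We restrict each $|\gamma_S|$ to a dyadic range, recalling that $|\gamma_S|>w$. For $p\leq w$, the condition $p\mid D(\mathbf c)$ then holds for a proportion $O(1/p)$ of the choices of the $\gamma_S$, and the condition $p\mid c_j$ holds for a proportion $O(p^{-2})$. Thus the mean value of~\eqref{eq:tail} is $O(v^{-1/2})$. There are $O(\cL^{m-1})$ choices of dyadic ranges, and the lemma follows.
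\end{proof}

Put $a_2=2^{2k-1}$ and, for odd $p$,
\[
a_p=\left(1-\frac1p\right)^{-2k}\left(\frac12+\frac12\left(1-\frac4{p-\chi(p)}\right)^k+\frac{m(1+\chi(p))}{p-1}\right).
\]

\begin{lemma}\label{lem:fixed}
For fixed $v\geq2$, we have
\[
\sum_{n\leq x}R_v(n)^k\sim\frac{x(\log x)^{m-1}}{(m-1)!}
\prod_{p\leq v}\left(1-\frac1p\right)^ma_p
\prod_{p>v}\left(1-\frac1p\right)^m\sum_{e\geq0}\frac{\rho(p^e)^k}{p^e}.
\]
\end{lemma}

\begin{proof}
Let $P=\prod_{p\leq v}p$. Write $n=n_1n_2$, where every prime factor of $n_1$ divides $P$ and $\gcd(n_2,P)=1$. We have $R_v(n)\ll_v\rho(n)$, and the series $\sum\rho(n_1)^k/n_1$ converges. By dominated convergence, we may therefore treat each $n_1$ separately.

For $z_1\in\Gamma_{n_1}$, the function $z_2\mapsto F_v(z_1z_2)$ on $(\ZZ[i]/P)^*$ is a linear combination of characters $\eta$ with $\eta(i)=1$. These are ray class characters of $\QQ(i)$. The function $\rho_\eta(n_2)=\sum_{z\in\Gamma_{n_2}}\eta(z)$ is multiplicative, and $|\rho_\eta|\leq\rho$. Suppose that $z\mapsto\eta(z)/\eta(\overline z)$ is non-trivial. By the prime number theorem for ray classes, there is then a constant $c>0$ such that $|\rho_\eta(p)|\leq2-c$ for a positive proportion of the split primes. Hence~\eqref{eq:shiu} gives
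\[
\sum_{n_2\leq x}|\rho_\eta(n_2)|^k=o(x\cL^{m-1}).
\]
By Minkowski's inequality, all such characters may be removed. The effect is to replace $F_v(z)$ by the average of $F_v(z\zeta/\overline\zeta)$ over $\zeta\in(\ZZ[i]/P)^*$.

This average factorises over the primes dividing $P$. Modulo an odd prime $p$, the quotient $\zeta/\overline\zeta$ is uniformly distributed over the $p-\chi(p)$ elements of norm $1$. If $p\mid n$, then $p$ divides $\re z\im z$ precisely when $p\mid z$. It follows that $R_v(n)$ may be replaced by $\rho(n_2)\prod_{p\leq v}(1-1/p)^{-2}s_p(n)$, where $s_2$ is the indicator function of $n\equiv2\bmod4$ and, by~\eqref{eq:circle},
\[
s_p(n)=\begin{cases}
1+\chi(p)&\text{if $p\mid n$},\\[4pt]
1-\dfrac{2+2(\frac np)}{p-\chi(p)}&\text{if $p\nmid n$},
\end{cases}
\]
for odd $p$.

For fixed $n_1$, the product $\prod_{p\leq v}s_p(n)^k$ is a linear combination of Jacobi symbols $\psi(n_2)=(\frac{n_2}q)$, where $q$ is an odd divisor of $P$. We have $\rho(p)^k=m(1+\chi(p))$ for odd $p$. The Dirichlet series of $\rho(n_2)^k\psi(n_2)$ is therefore $L(s,\psi)^mL(s,\psi\chi)^m$ times a series that converges absolutely for $\re s>1/2$. It has a pole of order $m$ at $s=1$ when $q=1$, and no pole otherwise. By Perron's formula, only $q=1$ contributes to the main term.

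Thus, for each odd $p\leq v$ not dividing $n_1$, we may replace $s_p(n)^k$ by the mean of its two possible values. Moreover, the sum of $\rho(n_2)^k$ over $n_2\leq x/n_1$ is asymptotic to $1/n_1$ times the expression in the lemma, with the factors $a_p$ omitted. Summing over $n_1$ produces $\prod_{p\leq v}a_p$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:moments}]
The product over $p>v$ in Lemma~\ref{lem:fixed} tends to $1$ as $v\to\infty$. Hence Lemmas~\ref{lem:truncate} and~\ref{lem:fixed} give
\begin{equation}\label{eq:model}
\sum_{n\leq x}R_w(n)^k\sim4^{-k}c_k\,x(\log x)^{m-1}.
\end{equation}

We next estimate $\sum_{n\leq x}|R(n)-R_w(n)|^k$ by means of Lemma~\ref{lem:concentration}. We always have $R(n)+R_w(n)\ll\cL^2\rho(n)$. By Cauchy--Schwarz, the exceptional integers therefore contribute $O(x)$ if $J$ is large enough. The other integers with $\rho(n)\geq\cL^2$ contribute
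\[
\ll\cL^{k+k\ve}\sum_{n\leq x}\rho(n)^{k/2}\ll x\cL^{k+2^{k/2-1}-1+k\ve},
\]
while those with $\rho(n)<\cL^2$ contribute
\[
\ll\cL^{(2+\ve)(k-1)}\sum_{n\leq x}\bigl(R(n)+R_w(n)\bigr)\ll x\cL^{2k-2+k\ve}.
\]
For $k\geq4$, both $k+2^{k/2-1}-1$ and $2k-2$ are at most $m-2$. Taking $\ve=1/(2k)$, we deduce from Minkowski's inequality that~\eqref{eq:model} also holds with $R$ in place of $R_w$.

It remains to remove the weights. Let $r'(n)$ count the representations $n=p^2+q^2$ with $\min\{p,q\}\leq N\cL^{-J}$. For $n\leq x$, we have
\[
\cL^{-2}R(n)\leq r(n)\leq(1+o(1))\cL^{-2}R(n)+r'(n).
\]
Now $r'(n)\leq\rho(n)$ and $\sum_{n\leq x}r'(n)\ll x\cL^{-J}$. If $J$ is large enough, it follows that
\[
\sum_{n\leq x}r'(n)^k\leq\Big(\sum_{n\leq x}r'(n)\Big)^{1/2}\Big(\sum_{n\leq x}\rho(n)^{2k-1}\Big)^{1/2}\ll x\cL^{-2}.
\]
This is negligible, since $m-2k-1\geq-1$. As $\cL=\frac12\log x$, a final application of Minkowski's inequality gives $M_k(x)\sim c_kx(\log x)^{m-2k-1}$.
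\end{proof}

\end{document}
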